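\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\tv}{\operatorname{TV}}
\newcommand{\eps}{\varepsilon}

\title{The largest hidden eigenvalue: Sharp limits for estimating the spectral norm of a covariance matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The largest eigenvalue of a covariance matrix is a basic parameter of multivariate analysis. When the dimension $p$ is comparable to the sample size $n$, it cannot be estimated consistently without assumptions on the spectrum. We determine exactly how well it can be estimated from Gaussian data with no such assumptions. The answer is governed by one number $\theta(\Sigma)$, the phase transition threshold of the Marchenko--Pastur equation. We give a simple estimator of $\theta(\Sigma)$ that is consistent uniformly over all dimensions and all covariance matrices. We then show that, for every $\Sigma$, an eigenvalue almost as large as $\theta(\Sigma)$ can be \emph{hidden} from all tests. It follows that when $p/n\to\gamma$, the spectral norm can be estimated to within a factor $(1+\sqrt\gamma)^{1/2}$, and no better. For a given accuracy, the optimal method needs less than a quarter of the data required by the best multiple of the largest sample eigenvalue. We also find the exact minimax absolute error, and the optimal accuracy of norm estimation from non-adaptive matrix-vector products.
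\end{abstract}

\section{Introduction}

The largest eigenvalue $\lambda_1$ of a covariance matrix $\Sigma$ is needed in many parts of statistics and scientific computing. It is the variance of the first principal component, and the worst variance of any normalized linear combination of the variables. In randomized linear algebra, it is the squared norm of a matrix seen only through its products with Gaussian vectors \citep{hmt}. Given $n$ observations in $p$ dimensions, the natural estimate is the largest sample eigenvalue $\ell_1$. When $p/n\to\gamma>0$, however, the ratio $\ell_1/\lambda_1$ can tend to any number between $1$ and $(1+\sqrt\gamma)^2$, depending on the rest of the spectrum.

There are two main families of corrections. The first gives consistent estimates of eigenvalues that are well separated from the others \citep{mestre,baiding}. The second recovers the overall distribution of the population eigenvalues \citep{elkaroui,lw,kv}. Its guarantees are averages over the spectrum, and so they do not control a single eigenvalue. For general $\Sigma$ one can fall back on bounds for the error of the sample covariance matrix \citep{kl}, which are sharp only up to constants. In the other direction, \citet{omh} showed that in white noise, a spike smaller than $1+\sqrt\gamma$ cannot be detected with vanishing error probabilities.

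This leaves two questions. What is the best possible accuracy for $\lambda_1$ when nothing is assumed about $\Sigma$? And for a general $\Sigma$, is the phase transition of the largest sample eigenvalue a limit for all methods, or only for principal component analysis (PCA)? To our knowledge both have been open. We answer them here for Gaussian data.

Both answers involve the \emph{threshold} $\theta=\theta(\Sigma)$, the unique number larger than $\lambda_1$ such that
\begin{equation}\label{eq:theta}
\sum_{j=1}^p\frac{\lambda_j^2}{(\theta-\lambda_j)^2}=n .
\end{equation}
If $\lambda_1$ is a well separated spike, then $\theta\approx\lambda_1$. If $\Sigma=I_p$, then $\theta=1+\sqrt{p/n}$.

Our first result is that $\theta$, unlike $\lambda_1$, can \emph{always} be estimated. The estimator is a harmonic mean of the distances from the sample eigenvalues to a point just above the largest one. Its relative error tends to zero with $n$, uniformly over $p$ and $\Sigma$.

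Our second result is that $\theta$ is the size of the largest eigenvalue that can be \emph{hidden}. For every $\Sigma$, a random rank one perturbation raises the top eigenvalue nearly to $\theta$, and no test detects it reliably, even if $\Sigma$ is known. If $\Sigma$ is known only up to a small error in operator norm, then no test does appreciably better than guessing.

Together these results give exact minimax constants. For instance, to estimate $\lambda_1$ within a fixed factor $\kappa>1$ for all $\Sigma$, the sample size
$$n=(1+o(1))\,\frac{p}{(\kappa^2-1)^2}$$
is necessary and sufficient as $p\to\infty$. The best multiple of $\ell_1$ needs $p/(\kappa-1)^2$ samples, which is more by a factor $(\kappa+1)^2>4$.

The closest earlier lower bounds are those of \citet{omh} and \citet{pwbm} for white noise. \citet{zm} find recovery thresholds in correlated noise when the signal has a given IID prior. We treat every covariance matrix, and we fix the size of the eigenvalue and find a least favorable prior. \citet{omh} and, under correlations, \citet{dob17} show that linear spectral statistics have nontrivial power below the threshold. Our Theorem~\ref{thm:tv} shows that this power does not survive an arbitrarily small fixed uncertainty about the null covariance. \citet{dl} study inference about the threshold in the proportional regime, under regularity conditions on the spectrum. Our Theorem~\ref{thm:est} needs no such conditions, and this uniformity is what the minimax results require.

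The paper is organized as follows. Section~\ref{sec:back} sets up notation and reviews the Marchenko--Pastur edge. Section~\ref{sec:est} presents the estimator of $\theta$. Section~\ref{sec:hide} shows how to hide an eigenvalue. Section~\ref{sec:minimax} derives the minimax constants, and Section~\ref{sec:matvec} applies them to matrix-vector products. Section~\ref{sec:disc} discusses limitations, and Section~\ref{sec:proofs} contains the proofs.

\section{Background}\label{sec:back}

\subsection{Notation}

The rows of the $n\times p$ data matrix $X$ are IID $\N(0,\Sigma)$, with $n\ge2$. We write $P_\Sigma$ for the law of $X$. The matrix $\Sigma\ne0$ has eigenvalues $\lambda_1\ge\dots\ge\lambda_p\ge0$. Its spectral norm is $\Vert\Sigma\Vert=\lambda_1$, and its Frobenius norm is $\Vert\Sigma\Vert_F$. We put
$$\mu=\tr(\Sigma)/n,\qquad \phi=\Vert\Sigma\Vert_F/\sqrt n .$$
The Gram matrix $K=XX^\top/n$ has eigenvalues $\ell_1\ge\dots\ge\ell_n$, with average $\bar\ell$. Its nonzero eigenvalues are those of the sample covariance matrix. For $u>\ell_1$ let
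$$s(u)=\frac1n\sum_{i=1}^n\frac1{u-\ell_i}.$$
We write $A\preceq B$ if $B-A$ is positive semi-definite, and $\tv$ for the total variation distance. The letter $C$ denotes an absolute constant, whose value can change from line to line.

\subsection{Random matrix theory}

For $t>\lambda_1$ define
$$\psi(t)=t+\frac1n\sum_{j=1}^p\frac{t\lambda_j}{t-\lambda_j}
=t+\mu+\frac1n\sum_{j=1}^p\frac{\lambda_j^2}{t-\lambda_j}.$$
This function is strictly convex, and \eqref{eq:theta} says that $\theta$ is its minimizer. The minimum $b=\psi(\theta)$ is the upper edge of the Marchenko--Pastur distribution associated with $\Sigma$. This characterization comes from \citet{sc}, and we use it in the form given by \citet{dpa}, whose variable is $v=-1/t$. In spiked models, an additional population eigenvalue $t>\lambda_1$ produces a sample eigenvalue near $\psi(t)$ if $t>\theta$, and no outlier if $t<\theta$ \citep{bbp,baiyao}.

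Our proofs do not use those limit theorems. They use the following elementary facts.

\begin{lemma}[Properties of the threshold]\label{lem:basic}
For every $\Sigma$,
$$\max(\lambda_1,\phi)\le\theta\le\lambda_1+\phi,\qquad \theta\le b-\mu\le2\theta,$$
and $\psi(t)-b\ge(t-\theta)^2/t$ for all $t>\lambda_1$.
\end{lemma}
\begin{proof}
In \eqref{eq:theta}, each $\theta-\lambda_j$ lies between $\theta-\lambda_1$ and $\theta$. This gives the first claim. The numbers $\pi_j=\lambda_j^2/\{n(\theta-\lambda_j)^2\}$ sum to one, and direct calculation gives
$$b-\mu=\theta+\sum_j\pi_j(\theta-\lambda_j),\qquad
\psi(t)-b=(t-\theta)^2\sum_j\frac{\pi_j}{t-\lambda_j}.$$
The other claims follow.
\end{proof}

\section{Estimating the threshold}\label{sec:est}

Above the edge, $1/s$ approximates the inverse of $\psi$. This is the basis of the usual estimator of a separated spike \citep{baiding}. At the edge itself, the inverse of $\psi$ equals $\theta$. We therefore evaluate $1/s$ slightly above $\ell_1$, as in Algorithm~\ref{alg}. The offset is proportional to $\ell_1-\bar\ell$, which is of the same order as $\theta$ even when $p$ is much larger than $n$.

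\begin{algorithm}
\caption{Threshold estimation}\label{alg}
\begin{algorithmic}[1]
\State \textbf{input}: Data $X\in\R^{n\times p}$.
\State Compute the eigenvalues $\ell_1\ge\dots\ge\ell_n$ of $XX^\top/n$, including zeros, and their mean $\bar\ell$.
\State $\hat u\gets\ell_1+n^{-1/4}(\ell_1-\bar\ell)$.
\State \textbf{return}: $\hat\theta=1/s(\hat u)$, the harmonic mean of $\hat u-\ell_1,\dots,\hat u-\ell_n$.
\end{algorithmic}
\end{algorithm}

Once the eigenvalues are available, the cost is $O(n)$. The user does not have to decide whether the data contain a spike.

\begin{theorem}[The threshold can always be estimated]\label{thm:est}
For all $n\ge2$, all $p\ge1$ and all $\Sigma\ne0$,
$$P_\Sigma\Bigl(\,\bigl|\hat\theta/\theta(\Sigma)-1\bigr|>Cn^{-1/8}\Bigr)\le Cn^{-1/4}.$$
\end{theorem}
\begin{proof}
See Section~\ref{pf:est}.
\end{proof}

The spectrum may have any number of spikes, gaps or clusters, and $p$ may be arbitrarily large. Since $\theta>\lambda_1$, the statistic $(1+Cn^{-1/8})\hat\theta$ is an upper confidence bound for $\lambda_1$, with coverage tending to one uniformly.

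\section{Hidden eigenvalues}\label{sec:hide}

We now show that this upper bound cannot be improved. First suppose that the null covariance is known exactly.

\begin{theorem}[No reliable detection below the threshold]\label{thm:one}
Let $0<\eta<1$ and suppose that $(1-\eta)\theta(\Sigma)>\lambda_1$. There is a random vector $w\in\R^p$ such that $\Vert\Sigma+ww^\top\Vert=(1-\eta)\theta(\Sigma)$ always, and for every event $B$,
$$\E_w\,P_{\Sigma+ww^\top}(B)\le\sqrt{P_\Sigma(B)/\eta}+\frac2{n\eta^2}.$$
\end{theorem}
\begin{proof}
See Section~\ref{pf:one}.
\end{proof}

Consider testing a known $\Sigma$ against all covariance matrices of norm at least $t$, along any sequence of problems with $n\to\infty$, and fix $\eta$. If $t\le(1-\eta)\theta$, then by Theorem~\ref{thm:one} the two error probabilities cannot both vanish. If $t\ge(1+\eta)\theta$, then by Theorem~\ref{thm:est} they both vanish for the test that rejects when $\hat\theta>(1+\eta/2)\theta$. So the phase transition of PCA is the detection limit for \emph{every} covariance matrix. The eigenvectors of $\Sigma$ are not needed to reach it.

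Theorem~\ref{thm:one} leaves room for tests with nontrivial power, and such tests exist. To get exact minimax constants we must defeat them too. We do this by adding many very small spikes under both hypotheses.

\begin{theorem}[No weak detection under an uncertain null]\label{thm:tv}
For each $0<\eta<1$ there are integers $n_0$ and $R$, depending only on $\eta$, with the following property. Let $n\ge n_0$, let $\Sigma\neq0$ have any dimension, and put $\theta=\theta(\Sigma)$. Then there are random covariance matrices $\Sigma_0$ and $\Sigma_1$ such that:
\begin{enumerate}
\item {\bf Low rank}: Each $\Sigma_i-\Sigma$ is positive semi-definite, with rank at most $R$.
\item {\bf Null}: $\Vert\Sigma_0-\Sigma\Vert\le\eta\theta$.
\item {\bf Alternative}: $(1-\eta)\theta\le\Vert\Sigma_1\Vert\le\theta$.
\item {\bf Indistinguishability}: $\tv(\E P_{\Sigma_0},\E P_{\Sigma_1})\le\eta$.
\end{enumerate}
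\end{theorem}
\begin{proof}
See Section~\ref{pf:tv}.
\end{proof}

\begin{corollary}[The threshold is the best upper bound]\label{cor:ucb}
Let $U$ be a statistic with $P_{\Sigma'}(U\ge\Vert\Sigma'\Vert)\ge1-\alpha$ for all $p\times p$ covariance matrices $\Sigma'$. Fix $\Sigma$ and $0<\eta<1$, and let $B$ be the event $U\ge(1-\eta)\theta(\Sigma)$. Then
$$P_\Sigma(B)\ge\eta\,\bigl\{1-\alpha-2/(n\eta^2)\bigr\}_+^2 .$$
For $n\ge n_0$, there is also a matrix $\Sigma_0$ with $\Vert\Sigma_0-\Sigma\Vert\le\eta\theta(\Sigma)$ and $P_{\Sigma_0}(B)\ge1-\alpha-\eta$.
\end{corollary}
\begin{proof}
If $(1-\eta)\theta\le\lambda_1$, both claims follow from the coverage of $U$ at $\Sigma$. Otherwise, $B$ has probability at least $1-\alpha$ under the alternatives of Theorems~\ref{thm:one} and~\ref{thm:tv}, and we apply those theorems.
\end{proof}

Thus, up to a factor $1+o(1)$, the threshold is the smallest upper bound for $\lambda_1$ that can be estimated with uniformly vanishing relative error.

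\section{Optimal estimation of the norm}\label{sec:minimax}

Let $\gamma_p=p/n$. Since $\phi\le\sqrt{\gamma_p}\,\lambda_1$, Lemma~\ref{lem:basic} places $\lambda_1$ in both of the intervals
\begin{equation}\label{eq:int}
\bigl[\theta/(1+\sqrt{\gamma_p}),\ \theta\bigr]\qquad\text{and}\qquad[\theta-\phi,\ \theta].
\end{equation}
We can estimate $\phi$ by the standard deviation of the sample eigenvalues,
$$\hat\phi=\Bigl\{\frac1n\sum_{i=1}^n(\ell_i-\bar\ell)^2\Bigr\}^{1/2}.$$
Suitable midpoints of the estimated intervals are then optimal.

\begin{theorem}[Exact minimax constants]\label{thm:mm}
Let $p/n\to\gamma\in(0,\infty)$, and let $\Sigma$ range over the nonzero $p\times p$ covariance matrices.
\begin{enumerate}
\item {\bf Relative error}: If $\kappa>(1+\sqrt\gamma)^{1/2}$, then $\hat\lambda=\hat\theta/(1+\sqrt{\gamma_p})^{1/2}$ satisfies
$$\inf_\Sigma P_\Sigma(\lambda_1/\kappa\le\hat\lambda\le\kappa\lambda_1)\to1.$$
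If $1\le\kappa<(1+\sqrt\gamma)^{1/2}$, then this infimum is at most $1/2+o(1)$ for every estimator.
\item {\bf Absolute error}:
$$\inf_{\hat\lambda}\ \sup_{\Vert\Sigma\Vert\le1}\E_\Sigma|\hat\lambda-\lambda_1|\to\frac{\sqrt\gamma}{2(1+\sqrt\gamma)}.$$
\item {\bf Adaptive error}: For all $n$, $p$ and $\Sigma$, with probability at least $1-Cn^{-1/4}$,
$$\bigl|(\hat\theta-\hat\phi/2)-\lambda_1\bigr|\le\frac{\Vert\Sigma\Vert_F}{2\sqrt n}+Cn^{-1/8}(\lambda_1+\phi).$$
The constant $1/2$ is optimal. If $c<1/2$ and $e_n\to0$, then every estimator has
$\inf_\Sigma P_\Sigma(|\hat\lambda-\lambda_1|\le c\phi+e_n\lambda_1)\le1/2+o(1)$.
\end{enumerate}
The lower bounds also hold for randomized estimators.
\end{theorem}
\begin{proof}
See Section~\ref{pf:mm}.
\end{proof}

For example, when $p=n$ the optimal factor is $\sqrt2$, while the best multiple of $\ell_1$ achieves a factor of $2$. Solving $\kappa^2=1+\sqrt{p/n}$ for $n$ gives the sample size stated in the introduction.

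\section{Matrix-vector products}\label{sec:matvec}

A standard way to check a randomized matrix approximation is to multiply the error matrix $A$ by a few random vectors, and estimate $\Vert A\Vert$ from the results \citep{dixon,hmt}. We call an algorithm \emph{non-adaptive} if it chooses $q_1,\dots,q_n$ in advance, possibly at random, and then sees only $Aq_1,\dots,Aq_n$. The stable rank of $A$ is $\Vert A\Vert_F^2/\Vert A\Vert^2$.

\begin{corollary}[Optimal non-adaptive norm estimation]
Let $r/n\to\gamma\in(0,\infty)$ as $n\to\infty$, and consider matrices $A$ of any size with stable rank at most $r$. If $\kappa>(1+\sqrt\gamma)^{1/4}$, then $n$ Gaussian products determine $\Vert A\Vert$ within a factor $\kappa$, with probability tending to one uniformly in $A$. If $1\le\kappa<(1+\sqrt\gamma)^{1/4}$, then every non-adaptive algorithm has worst case success probability at most $1/2+o(1)$.
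\end{corollary}
\begin{proof}
Gaussian products are IID $\N(0,\Sigma)$ with $\Sigma=AA^\top$, and $\tr\Sigma^2\le r\lambda_1^2$. So the first interval in \eqref{eq:int} contains $\lambda_1$ when $\gamma_p$ is replaced by $r/n$. Theorem~\ref{thm:est} then gives the first claim.

For the second, let $p=\lfloor r\rfloor$ and $A=\Sigma^{1/2}G$, where $G$ is a $p\times d$ standard Gaussian matrix. The stable rank of $A$ is at most $p$. We may assume that the queries are orthonormal, since they can be replaced by an orthonormal basis of an $n$-dimensional space containing them. Given the queries, the products are then IID $\N(0,\Sigma)$. If $d$ grows fast enough, then $\Vert GG^\top/d-I_p\Vert\to0$ in probability, so $\Vert A\Vert^2/(d\lambda_1)\to1$ uniformly in $\Sigma$. The squared output divided by $d$ is therefore an estimator to which Theorem~\ref{thm:mm}(1) applies.
\end{proof}

\section{Discussion}\label{sec:disc}

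We have shown that Gaussian data always determine $\theta(\Sigma)$, and that they cannot rule out a top eigenvalue just below it. This gives the exact accuracy with which the spectral norm can be estimated. It also tells us how to read the usual spike correction when no spike is visible: suitably regularized, it estimates the largest eigenvalue that could have been missed.

There are several limitations. All our results assume Gaussian data. We expect the estimator to work more generally, but we have not proved this. The rate $n^{-1/8}$ is what our short proof gives, and we do not claim that it is optimal. Our lower bounds for $\lambda_1$ in \eqref{eq:int} are sharp in the worst case, but not for each individual $\Sigma$. Finally, we do not treat the smallest eigenvalue, or eigenvalues in interior gaps of the spectrum.

\section{Proofs}\label{sec:proofs}

In the first three subsections, we work in an eigenbasis of $\Sigma$ and discard the coordinates with $\lambda_j=0$.

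\subsection{Proof of Theorem \ref{thm:est}}\label{pf:est}

By scaling we may take $\theta=1$. Then $\lambda_j<1$ and $\sum_j\lambda_j^2\le n$. Put $\eps=n^{-1/4}$. We may assume that $n$ exceeds an absolute constant, because otherwise the claim is trivial for large $C$. Write
$$K=\frac1n\sum_j\lambda_jg_jg_j^\top,$$
where the $g_j$ are the columns of a standard Gaussian $n\times p$ matrix $G$. Then
\begin{equation}\label{eq:mean}
\E\bar\ell=\mu,\qquad\var(\bar\ell)=2n^{-3}\sum_j\lambda_j^2\le2/n^2 .
\end{equation}

We use two classical inequalities.
\begin{itemize}
\item \citet{slepian}: Let $A$ and $B$ be continuous centered Gaussian processes on a compact set, with equal variances and $\E A_iA_j\ge\E B_iB_j$ for all $i,j$. Then $\Pr(\max A>x)\le\Pr(\max B>x)$ for all $x$.
\item \citet{bl}: If a probability measure $Q$ has a log-concave density with respect to the standard Gaussian measure, then $\var_Q(F)\le\E_Q\Vert\nabla F\Vert^2$ for every $F$ that is smooth near the support of $Q$.
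\end{itemize}

\subsubsection{The largest sample eigenvalue}

The first lemma uses the comparison process of \citet{gordon}.

\begin{lemma}\label{lem:up}
$\Pr(\ell_1>b+\eps)\le8\eps^2$.
\end{lemma}
\begin{proof}
Let $\zeta\in\R$, $h\in\R^n$ and $\xi\in\R^p$ be independent standard Gaussians, independent of $G$. For unit vectors $x\in\R^n$ and $y\in\R^p$, put $z=\Sigma^{1/2}y$ and
$$A_{x,y}=x^\top Gz+\zeta\Vert z\Vert,\qquad B_{x,y}=\Vert z\Vert\,h^\top x+\xi^\top z .$$
The difference of the covariances of these processes is $(1-x^\top x')(\Vert z\Vert\Vert z'\Vert-z^\top z')$. It is nonnegative, and vanishes on the diagonal, so Slepian's inequality applies. When $\zeta\ge0$ we have $\max A\ge\sqrt{n\ell_1}$. Also $\Vert z\Vert^2+y^\top(I-\Sigma)y=1$, so the Cauchy--Schwarz inequality gives $\max B\le\sqrt{nS}$, where
$$S=\frac1n\Bigl(\Vert h\Vert^2+\sum_j\frac{\lambda_j}{1-\lambda_j}\xi_j^2\Bigr).$$
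Hence $\Pr(\ell_1>b+\eps)\le2\Pr(S>b+\eps)$. Now $\E S=\psi(1)=b$, and $\var(S)=4/n$ by \eqref{eq:theta}. Chebyshev's inequality gives the bound $8/(n\eps^2)=8\eps^2$.
\end{proof}

\subsubsection{A one-sided Marchenko--Pastur equation}

Integration by parts and the Poincar\'e inequality are a standard route to the Marchenko--Pastur equation \citep{ps}. We need only one side of that equation, because $\psi$ has a minimum at $\theta$. This is why no regularity of the spectrum is required.

\begin{lemma}\label{lem:mp}
Let $a\le b+3\eps$ satisfy $\Pr(\ell_1\le a)\ge\eps$, and put $u=a+2\eps$. There are deterministic numbers $\bar s>0$ and $t>\lambda_1$ such that
$$\psi(t)\le u+C\eps,\qquad|t-1/\bar s|\le C\eps,\qquad
\E\bigl[(s(u)-\bar s)^2;\ \ell_1\le a\bigr]\le4/n .$$
\end{lemma}
\begin{proof}
Let $\chi=\min\{1,(a+\eps-\ell_1)_+/\eps\}$, so that $\E\chi\ge\eps$. Let $Q$ have density $\chi/\E\chi$ with respect to the law of $G$. Since $\ell_1$ is a convex function of $G$, this density is log-concave. On its support, $W=(uI-K)^{-1}$ is positive definite with $\Vert W\Vert\le1/\eps$. Write
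$$s=s(u)=\tr(W)/n,\qquad\bar s=\E_Qs,\qquad q_j=g_j^\top Wg_j/n,\qquad m_j=\E_Qq_j>0.$$

With the direction of $g_j$ and the other columns held fixed, $\chi$ is nonincreasing in $\Vert g_j\Vert$. So the moments of $\Vert g_j\Vert$ under $Q$ are at most their Gaussian values. In particular, $\E_Q\Vert g_j\Vert^2\le n$ and $\E_Qq_j^2\le4/\eps^2$. The gradient of $s$ in $g_j$ is $2\lambda_jW^2g_j/n^2$. The Brascamp--Lieb inequality therefore gives
\begin{equation}\label{eq:var}
\var_Q(s)\le\frac4{n^4\eps^4}\sum_j\lambda_j^2\,\E_Q\Vert g_j\Vert^2\le\frac4n=4\eps^4 .
\end{equation}
This proves the last claim, because $\chi=1$ when $\ell_1\le a$, and $\E\chi\le1$.

Next we bound $\bar s$ from below. By Lemma~\ref{lem:basic}, $u-\mu\le2+5\eps$. By \eqref{eq:mean}, $\E_Q|\bar\ell-\mu|\le\sqrt2/(n\eps)$. Using Jensen's inequality twice,
$$\bar s\ge\E_Q(u-\bar\ell)^{-1}\ge(u-\E_Q\bar\ell)^{-1}\ge1/4.$$

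The vector field $\chi Wg_j$, extended by zero, is Lipschitz with compact support. Gaussian integration by parts in $g_j$ gives
$$\E[\chi\,g_j^\top Wg_j]=\E\Bigl[\chi\Bigl\{\tr W+\frac{\lambda_j}n\bigl(g_j^\top Wg_j\,\tr W+g_j^\top W^2g_j\bigr)\Bigr\}\Bigr]+\E\bigl[(\nabla_{g_j}\chi)^\top Wg_j\bigr].$$
Almost everywhere $\Vert\nabla_{g_j}\chi\Vert\le2\lambda_j\Vert g_j\Vert/(n\eps)$, so the last term is at most $2\lambda_j/\eps^2$ in absolute value. We drop the nonnegative term $g_j^\top W^2g_j$ and divide by $n\E\chi\ge\eps^{-3}$. This gives
$$m_j\ge\bar s+\lambda_j\E_Q[sq_j]-2\eps\lambda_j\ge\bar s+\lambda_j\bar s\,m_j-6\eps\lambda_j ,$$
where the second step uses \eqref{eq:var} and the Cauchy--Schwarz inequality. With $\Delta=24\eps\le1/8$, we obtain
$$(1-\lambda_j\bar s)\,m_j\ge\bar s\,(1-\Delta\lambda_j)>0.$$
It follows that $\lambda_j\bar s<1$ for every $j$. Put $t=1/(\bar s-\Delta)$. Then $t>\lambda_1$ and $0\le t-1/\bar s\le32\Delta$. Since
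$$(1-\Delta\lambda_j)(1-\lambda_j/t)=1-\lambda_j\bar s+\Delta\lambda_j^2/t\ge1-\lambda_j\bar s,$$
we also have $m_j\ge\bar s\,t/(t-\lambda_j)$.

Finally, the identity $\tr(WK)=u\tr W-n$ reads $n^{-1}\sum_j\lambda_jq_j=us-1$. Taking expectations,
$$u\bar s-1=\frac1n\sum_j\lambda_jm_j\ge\bar s\,\{\psi(t)-t\}.$$
Thus $\psi(t)\le u+t-1/\bar s\le u+32\Delta$.
\end{proof}

\subsubsection{Finishing the proof}

Since $\psi\ge b$, Lemma~\ref{lem:mp} shows that every $a$ satisfying its conditions has $a\ge b-C\eps$. So there is an absolute constant $C_1>0$ with $\Pr(\ell_1\le b-C_1\eps)<\eps$.

By Lemma~\ref{lem:up}, we can also apply Lemma~\ref{lem:mp} with $a=b+2\eps$ and $a=b+3\eps$. The corresponding points are $u_0=b+4\eps$ and $u_1=b+5\eps$. In both cases Lemma~\ref{lem:basic} gives $(t-1)^2/t\le C\eps$, and hence $|\bar s-1|\le C\sqrt\eps$. We combine these facts with \eqref{eq:mean} and Chebyshev's inequality. With probability at least $1-C\eps$,
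$$b-C_1\eps<\ell_1\le b+\eps,\qquad|\bar\ell-\mu|\le\eps,\qquad|s(u_0)-1|+|s(u_1)-1|\le C\sqrt\eps .$$
On this event $1/2\le\ell_1-\bar\ell\le3$, by Lemma~\ref{lem:basic}. Therefore $\ell_1+\eps/2\le\hat u\le u_0$ and $u_1-\hat u\le C\eps$. In particular, $u_1-\ell_i\le C(\hat u-\ell_i)$ for all $i$. It follows that
\begin{align*}
0\le s(\hat u)-s(u_0)&=\frac1n\sum_i\frac{u_0-\hat u}{(\hat u-\ell_i)(u_0-\ell_i)}\\
&\le\frac Cn\sum_i\frac{\eps}{(u_1-\ell_i)(u_0-\ell_i)}=C\{s(u_0)-s(u_1)\}\le C\sqrt\eps .
\end{align*}
So $|s(\hat u)-1|\le C\sqrt\eps$, and $|\hat\theta-1|\le Cn^{-1/8}$. \qed

\subsection{Proof of Theorem \ref{thm:one}}\label{pf:one}

\subsubsection{The hidden spike}

Let $0<\tau<1$ be such that $t=(1-\tau)\theta>\lambda_1$. Define
$$r_j=\frac{\lambda_j}{t-\lambda_j},\qquad c_j=\frac{r_j}{\sum_kr_k^2},\qquad v_j=\sigma_j\sqrt{c_j},\qquad w=\Sigma^{1/2}v,$$
where the $\sigma_j$ are independent uniform signs. Then
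\begin{equation}\label{eq:sec}
w^\top(tI-\Sigma)^{-1}w=\sum_jr_jc_j=1 .
\end{equation}
So $tI-\Sigma-ww^\top$ is positive semi-definite and singular, which means that $\Vert\Sigma+ww^\top\Vert=t$.

Our weights $c_j$ minimize $\sum_jc_j^2$ subject to \eqref{eq:sec}. Since $t-\lambda_j\le(1-\tau)(\theta-\lambda_j)$, equation \eqref{eq:theta} gives
\begin{equation}\label{eq:snr}
\sum_jc_j^2=\Bigl(\sum_jr_j^2\Bigr)^{-1}\le\frac{(1-\tau)^2}n .
\end{equation}

\subsubsection{Second moments}

We whiten the data, replacing $X$ by $Y=X\Sigma^{-1/2}$. Under the covariance $\Sigma+\beta ww^\top$, we can write
$$Y=Z+\sqrt\beta\,fv^\top,$$
where $Z\in\R^{n\times p}$ and $f\in\R^n$ are standard Gaussian, and $Z,f,v$ are independent. Let $\Pi_\beta$ be the law of this matrix, for $0\le\beta\le1$.

We use the truncated second moment method \citep[see e.g.,][]{pwbm}. Let $\tilde\Pi_\beta$ be the law obtained by conditioning on $\Vert f\Vert^2\le(1+\tau)n$, and let $L_\beta=d\tilde\Pi_\beta/d\Pi_0$. By Chebyshev's inequality,
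\begin{equation}\label{eq:trunc}
\tv(\Pi_\beta,\tilde\Pi_\beta)\le2/(n\tau^2).
\end{equation}

\begin{lemma}\label{lem:second}
There are numbers $0\le d_k\le(1-\tau)^k$ such that, for all $\beta,\beta'\in[0,1]$,
$$\E_{\Pi_0}[L_\beta L_{\beta'}]=\sum_{k\ge0}d_k(\beta\beta')^k .$$
\end{lemma}
\begin{proof}
For a fixed matrix $H$, the likelihood ratio of $Z+H$ with respect to $Z$ is $\exp(\langle Y,H\rangle-\Vert H\Vert_F^2/2)$. The product of two such ratios has null expectation $\exp\langle H,H'\rangle$. Hence
$$\E_{\Pi_0}[L_\beta L_{\beta'}]=\E\exp\bigl\{\sqrt{\beta\beta'}\,(f^\top f')(v^\top v')\bigr\},$$
where primes denote independent copies, and $f,f'$ have the conditioned law. The exponent is symmetric about zero, so we may replace $\exp$ by $\cosh$ and expand. This gives the formula, with $d_k=\E(f^\top f')^{2k}\,\E(v^\top v')^{2k}/(2k)!$.

Conditioning leaves the direction of $f'$ uniform and decreases the moments of its length. So $\E(f^\top f')^{2k}\le(2k-1)!!\,\{(1+\tau)n\}^k$. Moments of sums of random signs are at most the Gaussian ones, so $\E(v^\top v')^{2k}\le(2k-1)!!\,(\sum_jc_j^2)^k$. Now use \eqref{eq:snr}, together with $\{(2k-1)!!\}^2\le(2k)!$ and $(1+\tau)(1-\tau)^2\le1-\tau$.
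\end{proof}

To prove Theorem~\ref{thm:one}, take $\tau=\eta$. Lemma~\ref{lem:second} gives $\E_{\Pi_0}L_1^2\le1/\eta$, so $\tilde\Pi_1(B)\le\sqrt{\Pi_0(B)/\eta}$ for every event $B$. Combining this with \eqref{eq:trunc} gives the result. \qed

\subsection{Proof of Theorem \ref{thm:tv}}\label{pf:tv}

If $\lambda_1\ge(1-\eta)\theta$, we take $\Sigma_0=\Sigma_1=\Sigma$. Otherwise we use the construction of Section~\ref{pf:one} with $\tau=\eta/2$. Then $t-\lambda_1\ge\tau\theta$, and so $r_j\le1/\tau$ for all $j$.

\subsubsection{Matching moments}

Priors with matching moments are a classical tool for lower bounds on functionals \citep{lns,cl}. We apply them to the strength $\beta$ of a spike. Choose in turn a number $T>0$, an integer $D\ge1$ and a number $\delta>0$, depending only on $\eta$, such that
$$e^{-T}\le\frac\eta4,\qquad(T+1)\sqrt{\frac{(1-\tau)^D}\tau}\le\frac\eta4,\qquad
D\delta\le\eta,\qquad(D+1)D^{D+1}\delta\le1 .$$
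Let $\alpha_0,\dots,\alpha_D$ be the Lagrange weights that extrapolate a polynomial of degree $D$ from the nodes $0,\delta,\dots,D\delta$ to the point $1$:
$$\alpha_m=\prod_{l\ne m}\frac{1-l\delta}{(m-l)\delta}.$$
Then $\sum_m\alpha_m(m\delta)^k=1$ for $0\le k\le D$, with $0^0=1$. Also $|\alpha_m|\le\delta^{-D}$. So for $k>D$, this sum is at most $(D+1)\delta^{-D}(D\delta)^{D+1}\le1$ in absolute value. By Lemma~\ref{lem:second},
\begin{equation}\label{eq:match}
\E_{\Pi_0}\Bigl(L_1-\sum_m\alpha_mL_{m\delta}\Bigr)^2=\sum_{k>D}d_k\Bigl\{1-\sum_m\alpha_m(m\delta)^k\Bigr\}^2\le\frac{4(1-\tau)^D}\tau .
\end{equation}

Let $\alpha_m^+$ and $\alpha_m^-$ be the positive and negative parts of $\alpha_m$, and put $M=\sum_m\alpha_m^+=1+\sum_m\alpha_m^-$. Let $\nu_0$ be the distribution with mass $\alpha_m^+/M$ at each $m\delta$. Let $\nu_1$ have mass $\alpha_m^-/M$ at each $m\delta$, and mass $1/M$ at $1$. Then
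$$\int\Pi_\beta\,d\nu_1(\beta)-\int\Pi_\beta\,d\nu_0(\beta)=\frac1M\Bigl(\Pi_1-\sum_m\alpha_m\Pi_{m\delta}\Bigr).$$
From \eqref{eq:trunc} and \eqref{eq:match} we get
\begin{equation}\label{eq:step}
\tv\Bigl(\int\Pi_\beta\,d\nu_0,\int\Pi_\beta\,d\nu_1\Bigr)\le\frac1M\sqrt{\frac{(1-\tau)^D}\tau}+\frac4{n\tau^2}.
\end{equation}

\subsubsection{Adding independent spikes}

Under $\nu_1$, a spike of full strength appears only with probability $1/M$. We therefore add $R=\lceil TM\rceil\le(T+1)M$ independent spikes. Let $w_a=\Sigma^{1/2}v_a$, $a=1,\dots,R$, be independent copies of $w$. For $i=0,1$ put
$$\Sigma_i'=\Sigma+\sum_{a=1}^R\beta_aw_aw_a^\top,$$
where the $\beta_a$ are IID from $\nu_i$, independent of the $w_a$. The whitened data are then distributed as $Z+\sum_a\sqrt{\beta_a}f_av_a^\top$, with independent summands. Change the law of one $\beta_a$ at a time from $\nu_0$ to $\nu_1$. Adding the other summands cannot increase total variation, so each change costs at most the right side of \eqref{eq:step}. Hence
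\begin{equation}\label{eq:total}
\tv(\E P_{\Sigma_0'},\E P_{\Sigma_1'})\le\frac\eta4+\frac{4R}{n\tau^2}.
\end{equation}

It remains to locate the top eigenvalues. Let $\Gamma$ be the Gram matrix of the vectors $(tI-\Sigma)^{-1/2}w_a$. Its diagonal entries equal one, by \eqref{eq:sec}. Each other entry has second moment
$$\sum_jr_j^2c_j^2=\frac{\sum_jr_j^4}{(\sum_jr_j^2)^2}\le\frac1{n\tau^2}.$$
So the event $\Vert\Gamma-I\Vert_F\le\tau$ fails with probability at most $R^2/(n\tau^4)$. On this event,
$$\sum_aw_aw_a^\top\preceq(1+\tau)(tI-\Sigma).$$
Since $(1+\tau)t\le\theta$, it follows that $\Vert\Sigma_0'-\Sigma\Vert\le D\delta\theta\le\eta\theta$ and $\Vert\Sigma_1'\Vert\le\theta$. Under $\nu_1$, some $\beta_a$ equals one, except with probability $(1-1/M)^R\le e^{-T}\le\eta/4$. In that case $\Vert\Sigma_1'\Vert\ge t\ge(1-\eta)\theta$.

Let $\Sigma_0$ and $\Sigma_1$ be $\Sigma_0'$ and $\Sigma_1'$ conditioned on these events. They have the first three properties. Conditioning changes each mixture by at most the probability of the excluded event. So by \eqref{eq:total},
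$$\tv(\E P_{\Sigma_0},\E P_{\Sigma_1})\le\frac\eta2+\frac{4R}{n\tau^2}+\frac{2R^2}{n\tau^4}.$$
This is at most $\eta$ once $n$ exceeds a number depending only on $\eta$. \qed

\subsection{Proof of Theorem \ref{thm:mm}}\label{pf:mm}

\subsubsection{Upper bounds}

Write $g=1+\sqrt{\gamma_p}$. By \eqref{eq:int}, $\theta/\sqrt g$ is within a factor $\sqrt g$ of $\lambda_1$. Theorem~\ref{thm:est} then gives part 1.

For part 2, $\lambda_1$ lies in the interval $[\min(\theta/g,1),\min(\theta,1)]$, whose length is at most $1-1/g$. The midpoint of this interval is a 1-Lipschitz function of $\theta$ with values in $[0,1]$, and $\theta\le g$. Replacing $\theta$ by $\hat\theta$ gives an estimator with risk at most $(1-1/g)/2+o(1)$.

For part 3, \eqref{eq:int} gives $|\theta-\phi/2-\lambda_1|\le\phi/2$, and we know that $\theta\le\lambda_1+\phi$. So we only need to control $\hat\phi$. We have
$$n\hat\phi^2=\Vert K-\mu I\Vert_F^2-n(\bar\ell-\mu)^2 .$$
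The $(i,j)$ entry of $K-\mu I$ is a centered Gaussian quadratic form. Its variance is $\phi^2/n$ if $i\ne j$, and $2\phi^2/n$ if $i=j$. Its fourth moment is thus at most $C\phi^4/n^2$. Entries with no index in common are independent, and at most $4n^3$ pairs of entries share an index. So $\Vert K-\mu I\Vert_F^2$ has mean $(n+1)\phi^2$ and variance at most $Cn\phi^4$. Also $\E\,n(\bar\ell-\mu)^2=2\phi^2/n$. By the Chebyshev and Markov inequalities, $|\hat\phi-\phi|\le Cn^{-1/8}\phi$ with probability at least $1-Cn^{-1/4}$.

\subsubsection{Lower bounds}

Fix a small $\eta$ and apply Theorem~\ref{thm:tv} to $\Sigma=I_p$, for which $\theta=g$. Then $\Vert\Sigma_0\Vert\le1+\eta g$ and $\Vert\Sigma_1\Vert\ge(1-\eta)g$. Suppose that no value of $\hat\lambda$ is acceptable both for some $\Sigma_0$ and for some $\Sigma_1$. Then the success probabilities under the two mixtures sum to at most $1+\eta$, even for a randomized estimator. So the worst case success probability is at most $(1+\eta)/2$.

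In part 1, this supposition holds when $\kappa^2(1+\eta g)<(1-\eta)g$. If $\kappa^2<1+\sqrt\gamma$, that is true for small $\eta$ and large $n$. In part 3, all but $R$ eigenvalues of $\Sigma_i$ equal one, and the others are bounded. So $\Vert\Sigma_i\Vert_F/\sqrt n\to\sqrt\gamma$ uniformly, and the allowed error tends to $c\sqrt\gamma$. The two norms differ by at least $\sqrt{\gamma_p}-2\eta g$, which exceeds twice the allowed error for small $\eta$ and large $n$. Letting $\eta\to0$ proves both lower bounds.

For part 2, apply Theorem~\ref{thm:tv} to $\Sigma=I_p/g$, for which $\theta=1$. For small $\eta$, both $\Sigma_0$ and $\Sigma_1$ have norm at most one. Moreover $\Vert\Sigma_0\Vert\le1/g+\eta$ and $\Vert\Sigma_1\Vert\ge1-\eta$. For every value of $\hat\lambda$,
$$(\hat\lambda-1/g-\eta)_++(1-\eta-\hat\lambda)_+\ge1-1/g-2\eta .$$
Integrate this against the minimum of the two mixture densities, which has mass at least $1-\eta$. The maximum risk is then at least $(1-\eta)(1-1/g-2\eta)/2$. Letting $n\to\infty$ and then $\eta\to0$ finishes the proof. \qed

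\end{document}
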